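\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\MA{\mathrm{MA}}\def\ep{\varepsilon}
\begin{document}

\title{Optimal transport for Gaussian multiplicative chaos.\\ A KPZ formula with three phases.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute how the optimal transport map from a planar Gaussian multiplicative chaos to the Lebesgue measure distorts Hausdorff dimension, when the parameter $\gamma$ is below an absolute constant. The KPZ formula holds for every fixed set of dimension at least $4/3+\gamma^2/9$. Below this threshold it fails, and we find the exact law that replaces it for sets in general position. We also obtain the formula for the inverse map. In this range of $\gamma$, this settles a question of Rhodes and Vargas. The cause is a phase transition in the shape of the Monge--Amp\`ere sections, which occurs at the points of thickness $\gamma/2$.
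\end{abstract}

\noindent{\bf Key words or phrases:} multiplicative chaos, optimal transport, Monge--Amp\`ere equation, Hausdorff dimension, KPZ.

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded open convex set, and let $M$ be the random measure
\begin{equation}\label{M}
M(dx)=e^{\gamma X(x)-\frac{\gamma^2}2\E[X(x)^2]}\,dx,\qquad
\E[X(x)X(y)]=\ln\frac1{|x-y|}+g_0(x,y),
\end{equation}
where $X$ is a centered Gaussian field and $g_0$ is smooth near the diagonal. This is Kahane's multiplicative chaos \cite{Ka}. It includes the Liouville measure and the log-normal multifractal random measures. Its structure exponent is
$$\xi(q)=\Big(2+\frac{\gamma^2}2\Big)q-\frac{\gamma^2}2q^2 .$$
The KPZ formula \cite{BS,DS,RVk} says that a fixed set $K$ whose dimension with respect to $M$ is $q$ has Euclidean dimension $\xi(q/2)$.

Rhodes and Vargas \cite{RV} used the optimal transport map $\Gamma$ from $M$ to the Lebesgue measure to build a metric with volume form $M$, namely a multiple of $|\Gamma(x)-\Gamma(y)|$. They asked whether this metric obeys the KPZ formula, and conjectured that its geodesics have dimension $1+\gamma^2/8$. The Liouville metric was constructed later \cite{DDDF,GM} and has its own KPZ formula \cite{GP}, but it is a different object. It depends locally on $X$, whereas $\Gamma$ solves the nonlinear elliptic equation
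\begin{equation}\label{MAeq}
\Gamma=\nabla u,\qquad \det D^2u=cM .
\end{equation}
The regularity theory of Caffarelli \cite{Ca} and its extensions (see \cite{FJh}) assume that the right-hand side is doubling, which $M$ is not.

The aim of this paper is to answer the question. For small $\gamma$ and a set $K$ in general position, we prove that $q=\dim\Gamma(K)$ is given by $\dim K=F(q)$, where
\begin{equation}\label{F}
F(q)=\begin{cases}
q,&0\le q\le1,\\[2pt]
q+\frac{\gamma^2}2(q-1)(2-q),&1\le q\le\frac43,\\[2pt]
\xi(q/2)=q+\frac{\gamma^2}8q(2-q),&\frac43\le q\le2 .
\end{cases}
\end{equation}
Only the last branch is the KPZ formula.

The closest earlier work is that of Daskalopoulos and Savin \cite{DaS} on $\det D^2u=|x|^\sigma$. They show that the sections at the origin are round if $\sigma<0$, and that the round behavior is unstable if $\sigma>0$. We borrow their idea of comparing $u$, in an elongated section, with a solution whose right-hand side depends on one variable, and of studying the latter by Pogorelov's estimate and a partial Legendre transform. Here the comparison must be quantitative, must avoid doubling, and must hold at exceptional points. We must also show that the unstable behavior has measure zero. Our estimate on thin tubes is of the kind proved by Falconer and Jin \cite{FJ} and Shmerkin and Suomala \cite{SS}.

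\section{Background and main results}

We write $\dim$ for Hausdorff dimension and $\MA(u)$ for the Monge--Amp\`ere measure of a convex function (see Appendix \ref{app}). We let $M_\alpha$ be the chaos of the same field $X$ with parameter $\alpha$, so that $M=M_\gamma$ and $M_0$ is the Lebesgue measure.

A \emph{solution} is a convex function $u:\Omega\to\R$ such that $\MA(u)=fM$ for some smooth $f>0$. No boundary condition is imposed, and $u$ and $f$ may depend on $X$ in any way.

\subsection{Reminder of the construction of the measures}\label{cons}

Let $\phi\ge0$ be smooth, radial, positive definite and supported in the unit disc, with $\phi(0)=1$. Let $(Y_j)_{j\ge1}$ be independent smooth stationary centered Gaussian fields with covariances
$$C_j(x-y)=\int_{2^{j-1}}^{2^j}\phi(s(x-y))\,\frac{ds}s .$$
Thus $0\le C_j\le C_j(0)=\ln2$, and $C_j$ vanishes outside $B(0,2^{1-j})$. Put
$$X_n=\sum_{j\le n}Y_j,\qquad \rho^\alpha_n=2^{-\alpha^2n/2}e^{\alpha X_n},\qquad\rho_n=\rho_n^\gamma .$$
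For the field $\sum_jY_j$, the chaos $M_\alpha$ is the weak limit of $\rho_n^\alpha\,dx$.

It suffices to treat this field, by the following form of an argument of \cite{JSW}. On a small disc, the covariance in \eqref{M} exceeds that of $\sum Y_j$ by a smooth kernel $c$. Extend $c$ periodically and write $c=\sum c_{jl}\,e_j\otimes e_l$ in a real Fourier basis. With $d=\sum_{j,l}|c_{jl}|\,e_j\otimes e_j$, both $d$ and $c+d$ are smooth covariances. The two fields therefore have the same law after independent smooth fields are added to them. So they can be coupled in such a way that their chaos measures differ by smooth positive factors. Our statements are local and insensitive to such factors. In the proofs we thus take $X=\sum Y_j$ and let $\Omega$ be a disc.

Given positive measures $\pi=(\pi_j)$ of mass at most $1$, let $\P^\pi$ be the law obtained by shifting each $Y_j$ by $C_j*\pi_j$. Equivalently, the law of $Y_j$ is weighted by $\exp\int Y_j\,d\pi_j$ and normalized. We write $\P^{\alpha,x}$ when $\pi_j=\alpha\delta_x$ for all $j$.

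We use the following standard facts \cite{Ka,RVr}. Let $\nu\ne0$ be a compactly supported measure with $\nu(B(x,r))\le Cr^\kappa$, and let $\alpha^2<\kappa$. Then $\nu^\alpha=\lim\rho^\alpha_n\nu$ is almost surely nonzero, and its lower local dimension is at least $\kappa-\alpha^2/2$ at $\nu^\alpha$-a.e.\ point. Moreover,
\begin{equation}\label{root}
\E\int G(X,x)\,\nu^\alpha(dx)=\int\E^{\alpha,x}[G(X,x)]\,\nu(dx)\qquad(G\ge0).
\end{equation}
Finally, the $M_\alpha$-mass of a square has finite negative moments.

\subsection{The dimension formulae}

There is an absolute constant $\gamma_0>0$ for which the next three theorems hold when $0<\gamma\le\gamma_0$. Almost surely, every solution is then strictly convex and $C^1$ (Lemma \ref{reg}), so $\Gamma=\nabla u$ is a homeomorphism onto its image. We equip the similarities $g(z)=g_1z+g_2$ of $\mathbb C=\R^2$ with the Lebesgue measure $dg$ on $\mathbb C^2$.

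\begin{theorem}\label{main}
Fix a bounded Borel set $K$. Almost surely, the following holds for every solution.
\begin{enumerate}
\item If $K\subset\Omega$, then $F(\dim\Gamma(K))\le\dim K$.
\item If $K\subset\Omega$ and $\dim K\ge\frac43+\frac{\gamma^2}9$, then $\xi\big(\frac12\dim\Gamma(K)\big)=\dim K$.
\item For almost every similarity $g$ such that $gK\subset\Omega$, we have $F(\dim\Gamma(gK))=\dim K$.
\end{enumerate}
\end{theorem}

Since $F(4/3)=4/3+\gamma^2/9$, the KPZ formula fails for almost every copy of $K$ when $0<\dim K<4/3+\gamma^2/9$.

\begin{theorem}\label{inv}
Fix a compact set $K$ whose Hausdorff and upper Minkowski dimensions both equal $q$. Almost surely, for every solution,
$$\operatorname*{ess\,sup}_g\ \dim\Gamma^{-1}(gK)=2-F(2-q).$$
\end{theorem}

\subsection{The shape of the sections}

The section of $u$ at $x$ with height $h$ is
$$S_h=S_h(x)=\{u_x<h\},\qquad u_x(y)=u(y)-u(x)-\nabla u(x)\cdot(y-x).$$
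Let $a(h)$ be its diameter and $b(h)$ its minimal width.

\begin{theorem}\label{sec}
Fix $\alpha\in[0,\gamma]$ and put $\sigma=\gamma^2/2-\alpha\gamma$. Almost surely, for every solution and $M_\alpha$-a.e.\ $x\in\Omega$, as $h\to0$,
\begin{align*}
a(h)&=h^{\frac1{2+\sigma}+o(1)},& b(h)&=h^{\frac12+o(1)}&&\text{if }\alpha<\gamma/2,\\
a(h)&=h^{\frac2{4+\sigma}+o(1)},& b(h)&=h^{\frac2{4+\sigma}+o(1)}&&\text{if }\alpha\ge\gamma/2 .
\end{align*}
\end{theorem}

Here is the heuristic picture. An elongated section averages the field along its long axis, so the equation there sees only one variable, and the largest eigenvalue of $D^2u$ is frozen. This eigenvalue moves only when the section is round, and then it equals $\rho_n^{1/2}$. It therefore follows the running maximum of $\rho_n^{1/2}$, while the product of the two eigenvalues is $\rho_n$. Inserting these values in Falconer's singular value function \cite{Fa} gives \eqref{F}.

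The smallness of $\gamma$ is used to obtain a fixed high moment in Proposition \ref{tube}. We expect the three theorems to hold for all $\gamma<\sqrt2$, but we do not prove this. Nor do we know whether Theorem \ref{main}(3) holds for each fixed $g$.

\section{Applications}

\subsection{The KPZ problem for the transport metric}

Let $\Omega=B_R$ be a disc, as in \cite{RV}. By Brenier's theorem \cite{Br}, there is a convex function $w$ on $B_R$ such that $\chi=\nabla w$ pushes the normalized Lebesgue measure forward to $M/M(B_R)$. Let $u$ be the Legendre transform of $w$. A point of differentiability $p$ of $w$ belongs to $\partial u(E)$ exactly when $\chi(p)\in E$. Hence $\MA(u)$ is a constant multiple of $M$. So $u$ is a solution, and $\Gamma=\nabla u$ is the optimal map of \cite{RV}.

The dimension of $K$ in the transport metric is $\dim\Gamma(K)$, which Theorem \ref{main} computes. It was conjectured in \cite[Section 3.1]{RV} that $\chi$ sends a set of dimension $q$ to a set of dimension $\xi(q/2)$. The value given by Theorem \ref{inv} is instead
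$$q-\tfrac{\gamma^2}8q(2-q)\ \text{ on }[0,\tfrac23],\qquad q-\tfrac{\gamma^2}2q(1-q)\ \text{ on }[\tfrac23,1],\qquad q\ \text{ on }[1,2].$$
This is strictly smaller than $\xi(q/2)$ for $0<q<2$.

\subsection{Geodesics}

The geodesics of the transport metric are the images of segments under $\chi$. The conjectured value $1+\gamma^2/8$ can be ruled out with no restriction on $\gamma$, by the classical fact that gradients of convex functions have bounded variation.

\begin{proposition}
Let $0<\gamma<2$. For almost every compact segment $I\subset B_R$, the set $\chi(I)$ lies on a rectifiable curve.
\end{proposition}

\begin{proof}
The mollifications $w_\ep$ of $w$ have Hessians locally bounded in $L^1$. By Fatou's lemma, for almost every $I$, the curves $\nabla w_\ep(I)$ have bounded length along a subsequence. A further subsequence converges to a rectifiable curve. This curve contains $\chi(I)$, since $\nabla w_\ep\to\chi$ wherever $w$ is differentiable.
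\end{proof}

\section{Proofs}

For a convex set $U$, let $a_U$ be its diameter and $b_U$ its minimal width. Its area is at least $a_Ub_U/2$.

\subsection{The chaos in thin tubes}

\begin{proposition}\label{tube}
For each $p\ge1$ and all sufficiently small $\gamma\ge0$, there are random variables $Z_n(x)\in[2,\infty]$ with $\sup_{n,x,\pi}\E^\pi[Z_n(x)^p]<\infty$ and the following properties. Write $Z=Z_n(x)$, $\rho=\rho_n(x)$ and $r=2^{-n}$. For every convex $U\subset B(x,r)$,
\begin{equation}\label{T1}
Z^{-1}(a_U/r)^2\,\rho\,r\,b_U\le M(U)\le Z\rho\,r\,b_U .
\end{equation}
For every strip of width $b\le r$, with coordinate $y_1$ along it, there is a smooth function $m>0$ such that, for all convex $U\subset B(x,r)$ contained in the strip,
\begin{equation}\label{T2}
\Big|M(U)-\int_Um(y_1)\,dy\Big|\le Z\,(b/r)^{1/9}\rho\,r\,b .
\end{equation}
\end{proposition}

\begin{proof}
For $|z|\le2$ put $\Phi_j(z)=X_{n+j}(x+rz)-X_n(x)$ and $w_j=2^{-\gamma^2j/2}e^{\gamma\Phi_j}$. Consider the conditions
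\begin{itemize}
\item[(a)] $\gamma|\Phi_j|\le(j\ln2)/20$ and $|\nabla\Phi_j|\le4^j$ on $B(0,2)$;
\item[(b)] $|\int_I(w_{j+1}-w_j)|\le2^{-j/3}$ for all segments $I\subset B(0,2)$.
\end{itemize}
Uniformly in $n,x,\pi$, the mean and variance of $\Phi_j(z)$ are at most $j\ln2+C$ in absolute value. The gradient bound in (a) fails with probability at most $Ce^{-cj^2}$. A union bound on a grid of mesh $4^{-j}$ then shows that (a) fails with probability at most $C2^{-(p+1)j}$, if $\gamma$ is small. Condition (a) implies $2^{-j/10}\le w_j\le2^{j/10}$.

If (a) holds for $j$ and $j+1$, it is enough to check (b), with half the bound, for the $O(2^{16j})$ segments with endpoints on a grid of mesh $2^{-4j}$. Condition on the first $n+j$ layers, assume (a) for $j$, and cut such a segment into $O(2^j)$ pieces of length at most $2^{-j}$. Under $\P$ their contributions are centered and finitely dependent, with $L^l$ norms at most $C_l2^{-9j/10}$. By Rosenthal's inequality the sum has $L^l$ norm at most $C_l2^{-2j/5}$ for every $l\ge2$. The probability of failure thus decays faster than any power of $2^{-j}$. This remains true under $\P^\pi$, because the density of one shifted layer is bounded in $L^2$.

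Let $J$ be the least integer such that (a) and (b) hold for all $j\ge J$, and put $Z=C2^J$. Then $Z$ has the required moment. For $j\ge J$ and every segment $I$,
\begin{equation}\label{line}
\Big|\lim_l\int_Iw_l-\int_Iw_j\Big|\le C2^{-j/3}.
\end{equation}
In particular $\int_Uw_l$ converges uniformly over convex sets $U$. Its limit is continuous in $U$, and so it is the rescaled $M$-mass of $U$.

Now take $r=\rho=1$ and integrate over the chords of $U$ parallel to its narrowest strip. The upper bound in \eqref{T1} is \eqref{line} with $j=J$. For the lower bound, the chords of length at least $a_U/4$ fill half of the width. Take the least $j\ge J$ with $C2^{-j/3}\le2^{-j/10}a_U/8$. Each of these chords then has mass at least $c2^{-J/10}a_U^2$.

For \eqref{T2}, choose $j$ with $8^{-j-1}<b\le8^{-j}$. If $j\ge J$, let $m$ be the restriction of $w_j$ to a line of the strip that meets $B(0,1)$. Then $|w_j-m|\le C2^{-j/3}$ on $U$ by (a), and \eqref{line} concludes. If $j<J$, take $m=1$.
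\end{proof}

We shall take $p=4A$, where $A$ is the absolute constant of Proposition \ref{fund}. This determines $\gamma_0$. We write $Z_n^\alpha$ for the variables associated with $M_\alpha$, $\alpha\le\gamma$. A point $x$ is \emph{$\alpha$-regular} if
$$X_n(x)/n\to\alpha\ln2,\qquad Z_n(x)=2^{o(n)},\qquad Z_n^\alpha(x)=2^{o(n)} .$$
At such a point $\rho_n=2^{-\sigma n+o(n)}$ and $\rho_n^\alpha=2^{\alpha^2n/2+o(n)}$. By \eqref{root} and the Borel--Cantelli lemma, almost surely $\nu^\alpha$-a.e.\ point and $M_\alpha$-a.e.\ point is $\alpha$-regular.

\medskip\noindent{\bf Convention.} Shrinking the disc $\Omega$, we fix an integer $C_*$ and consider solutions with $|\ln f|+|\nabla\ln f|\le C_*$. The events below depend on the solution only through $C_*$, which takes countably many values. We multiply $Z_n$ by a constant depending on $C_*$. Then $\mu=fM$ satisfies \eqref{T1}, and also \eqref{T2} with exponent $1/18$, whenever $B(x,2r)\subset\Omega$. To see the latter, cut $U$ into slabs of length $r(b/r)^{1/18}$ and multiply $m$ by the restriction of $f$ to a line of the strip.

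\subsection{Three lemmas}

The first lemma follows classical planar arguments of Alexandrov.

\begin{lemma}\label{reg}
Let $v$ be convex on $B(0,1)$, with $\Lambda^{-1}a_U^2b_U\le\MA(v)(U)\le\Lambda b_U$ for all convex $U$. Then $v$ is strictly convex and $C^1$. If also $|\nabla v|\le\Lambda$, there is $c=c(\Lambda)>0$ such that $S_c(y)\subset B(y,1/4)$ for $|y|\le1/2$.
\end{lemma}

\begin{proof}
Suppose that $v$ is affine on a segment, say $[-3s,3s]\times\{0\}$. All relative interior points of the segment have the same subdifferential. After subtracting an affine function, we may assume that $v\ge0$ and that $v$ and $\partial_2^+v$ vanish at these points. The maximum $G$ of $v$ on $[-2s,2s]\times[0,2t]$ is then $o(t)$. On $(-s,s)\times(0,t)$ the subgradients lie in $[-G/s,G/s]\times[0,G/t]$. So this rectangle has mass $o(t)$, a contradiction.

Suppose that $\partial v(x)$ contains a segment, and form the section of height $h$ with the slope at its midpoint. Its width is $O(h)$, and its diameter $a$ tends to $0$ with $h$. But \eqref{alex} gives $h^2\le C(ah)(\Lambda h)$, a contradiction.

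The last assertion follows by compactness. Indeed, the lower bound on closed rectangles passes to uniform limits, so these limits are strictly convex.
\end{proof}

By \eqref{T1} with $n=0$ and rational $x$, almost surely every solution is strictly convex and $C^1$.

\begin{lemma}\label{stab}
Let $S$ be an open convex set of diameter at most $2$. Let $v,\bar v$ be convex on $S$ and equal to the same constant on $\partial S$. Suppose that their Monge--Amp\`ere measures have mass at most $1$, and differ by at most $\ep\le1$ on every convex set. Then $|v-\bar v|\le C\ep^{1/35}$.
\end{lemma}

\begin{proof}
Assume $0\in S$. For $\tau\le1$ put $\varphi=(v+\tau(|y|^2-4)-\bar v)_+$, extended by zero. By \eqref{alex}, its $C^{1/2}$ norm is bounded. The comparison principle gives
$$\MA(v)(\{\varphi>t\})+4\tau^2|\{\varphi>t\}|\le\MA(\bar v)(\{\varphi>t\})\qquad(t>0).$$
Integrate in $t$, and approximate $\varphi$ by constants on a grid of mesh $\ep^{2/5}$. We get
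$$c\tau^2(\max\varphi)^5\le4\tau^2\int\varphi\,dy\le\int\varphi\,d\big(\MA(\bar v)-\MA(v)\big)\le C\ep^{1/5}.$$
Take $\tau=\ep^{1/35}$, and then exchange $v$ and $\bar v$.
\end{proof}

\begin{lemma}\label{lin}
Let $W\ge0$ be a smooth solution of $W_{11}+m(y_1)W_{pp}=0$ on $[-d,d]\times[-\frac14,\frac14]$, with $m>0$ smooth. Suppose that $\int W(y_1,p)\,dp\le1$ for each $y_1$. Put $m_*=\min_\pm\int_0^d(d-t)\,m(\pm t)\,dt$. Then
$$W(0,p_0)\le C\Big(m_*^{-1/2}+d\int_{-d}^dm\Big)\qquad(|p_0|\le1/8).$$
\end{lemma}

\begin{proof}
Let $B,B'$ be independent Brownian motions from $0$. Let $\tau$ be the exit time of $B$ from $(-d,d)$, and put $T_t=\int_0^tm(B_s)\,ds$. The process $(B_t,p_0+B'_{T_t})$ has generator $\frac12(\partial_1^2+m\,\partial_p^2)$. Take a smooth cutoff $\zeta(p)$ supported in $(-\frac14,\frac14)$ and equal to $1$ for $|p|\le\frac3{16}$. Then
$$(\partial_1^2+m\,\partial_p^2)(\zeta W)=m\,\big(2(\zeta'W)_p-\zeta''W\big).$$
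Apply Dynkin's formula to $\zeta W$ and condition on $B$. The Gaussian density of variance $T$ is at most $T^{-1/2}$. At distance at least $1/16$ from its center, this density and its derivative are bounded uniformly in $T$. Hence
$$W(0,p_0)\le\E[T_\tau^{-1/2}]+C\,\E[T_\tau].$$
We have $\E[T_\tau]\le d\int_{-d}^dm$. For $z>0$, the function $\varphi(t)=\E_t[e^{-zT_\tau}]$ is convex, solves $\varphi''=2zm\varphi$, and equals $1$ at $\pm d$. Integrating on a side where it increases away from $0$ gives $\varphi(0)\le(1+2zm_*)^{-1}$. Integrating this against $z^{-1/2}dz$ gives $\E[T_\tau^{-1/2}]\le Cm_*^{-1/2}$.
\end{proof}

\subsection{Fundamental result}

Fix a solution. From now on $x$ ranges over a closed disc $\Omega_0\subset\Omega$. The \emph{level} of a height $h$ at $x$ is the integer $i=i(h)$ with $2^{-i-2}<a(h)\le2^{-i-1}$. We only use heights $h\le h_*$, where $h_*$ is so small that $i\ge0$ and $B(x,2^{1-i})\subset\Omega$ for all $x\in\Omega_0$. By convexity, $S_{2h}\subset B(x,2^{-i})$. Define
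$$N(h)=\frac{a(h)}{b(h)},\qquad P(h)=\sup_{S_h}|\nabla u_x|,\qquad\lambda(h)=\frac{P(h)^2}h,\qquad r(h)=\frac h{P(h)} .$$
Here $N$ is the eccentricity, and $\lambda$ stands for the largest eigenvalue of $D^2u$. The functions $a$ and $P$ are continuous in $h$. With $L(x,r)=r^{-1}\sup_{B(x,r)}|\nabla u_x|$, we have
\begin{equation}\label{triv}
B(x,r(h))\subset S_h,\quad L(x,r(h))\le\lambda(h),\quad\lambda(h)\ge\frac h{b(h)^2},\quad\lambda(\theta h)\le\frac{\lambda(h)}\theta\quad(\theta\le1).
\end{equation}
Write $Z=Z_{i(h)}(x)$ and $\rho=\rho_{i(h)}(x)$. The symbol $\approx$ means equality up to a factor $Z^{\pm C}$, with $C$ absolute.

\begin{proposition}\label{fund}
There are absolute constants $A,C_0\ge1$ and $c_0\in(0,1)$ such that
\begin{equation}\label{shape}
ab\,\rho^{1/2}\approx h,\qquad\lambda(h)\approx h/b^2\approx N\rho^{1/2},\qquad r(h)\approx b,
\end{equation}
with factors $Z^{\pm A}$. Moreover, if $N(h)\ge Z^A$ and $N(h)^{-c_0}\le\theta\le1$, then
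\begin{equation}\label{step}
Z^{-A}\lambda(h)\le\lambda(\theta h)\le C_0\,\lambda(h).
\end{equation}
\end{proposition}

It is essential that $C_0$ does not depend on $Z$.

\begin{proof}
\emph{Step 1: normalization.} Take the first axis along the narrowest strip containing $S_h$. Put $v(y)=u_x(x+(ay_1,by_2))/h$ and $S=\{v<1\}$. The set $S$ lies in a unit square and has area at least $1/2$, so it contains a disc of absolute radius. Let $t=(ab/h)^2\rho$.

By \eqref{T1}, the $\MA(v)$-mass of $\{v<2\}$ is at most $Z^Ct$, and that of the concentric disc of half the radius is at least $Z^{-C}t$. The second mass is bounded, because $\nabla v$ is bounded on that disc. The first is bounded below, by \eqref{alex}. So $t\approx1$. Now \eqref{alex} shows that $S$ is at distance at least $Z^{-C}$ from $\partial\{v<2\}$. Hence $|\nabla v|\le Z^C$ on $S$. Together with \eqref{triv}, this proves \eqref{shape}.

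\emph{Step 2: comparison.} By \eqref{T2}, there is a smooth $m>0$ such that $\MA(v)$ and $m(y_1)\,dy$ differ by at most $Z^CN^{-1/18}$ on convex subsets of $S$. Let $\bar v$ solve $\det D^2\bar v=m(y_1)$ in $S$, with $\bar v=1$ on $\partial S$. It is smooth in $S$. Lemma \ref{stab}, applied after scaling, gives
$$\ep:=\sup|v-\bar v|\le Z^CN^{-c}.$$
For $A$ large and $c_0$ small, the hypotheses of \eqref{step} ensure that $\ep\le\theta^2$. We may assume $\theta\le1/100$, since otherwise \eqref{step} follows from \eqref{triv} and \eqref{shape}.

\emph{Step 3: upper bound.} Let $G=\sup_S|v_2|\ge1$, so that $\lambda(h)\ge G^2h/b^2$. From a point of $\{\bar v<1/2\}$, a vertical move of length $1/(4G)$ stays in $S$ and changes $\bar v$ by at most $1/4+2\ep$. Thus $|\bar v_2|\le2G$ on that set. Lemma \ref{pog} gives $\bar v_{22}\le80G^2$ on $\{\bar v<1/4\}$.

Let $v(y)<\theta$ and $s=\sqrt\theta/G$. The segment joining the points $y\pm se_2$ lies in $\{\bar v<1/4\}$, so
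$$v(y+se_2)+v(y-se_2)\le2\theta+80\theta+4\ep\le86\theta .$$
Since $v\ge0$ is convex, $|v_2(y)|\le86G\sqrt\theta$. In the original coordinates this yields
$$\lambda(\theta h)\le86^2\,\frac{G^2h}{b^2}+\frac{Z^Ch}{\theta a^2}\le\Big(86^2+\frac{Z^C}{\theta N^2}\Big)\lambda(h)\le C_0\lambda(h).$$

\emph{Step 4: lower bound.} Choose $d=Z^{-C}$ with $[-d,d]^2\subset\{v\le1/4\}$. For $|y_1|\le d$, we have $\bar v(y_1,0)\le1/2$, and the vertical chord of $S$ has length at most $1$. So $\bar v_2$ takes every value in $[-\frac14,\frac14]$ on this chord.

Use the coordinates $(y_1,p)$ with $p=\bar v_2$. The partial Legendre transform $\bar w=py_2-\bar v$ satisfies $\bar w_{11}+m\bar w_{pp}=0$. Hence $W=\bar w_{pp}=1/\bar v_{22}$ satisfies the same equation, and $\int W\,dp\le1$. Apply \eqref{T1} and Step 2 to the square $[-d,d]^2$ and to the rectangles $\pm[0,d/2]\times[-d,d]$. For $A$ large they give $\int_{-d}^dm\le Z^C$ and $m_*\ge Z^{-C}$. By Lemma \ref{lin}, $\bar v_{22}\ge Z^{-C}$ at those points of the vertical axis where $|\bar v_2|\le1/8$.

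For $s\le d$, split $\{0\}\times[-s,s]$ into the three intervals on which $\bar v_2<-1/8$, $|\bar v_2|\le1/8$ and $\bar v_2>1/8$. One of them has length at least $2s/3$. So $\bar v$ oscillates by at least $Z^{-C_1}s^2$ on this segment, with $C_1$ absolute. As $v\ge0$, we get
$$\max_{|y_2|\le s}v(0,y_2)\ge Z^{-C_1}s^2-2\ep .$$
Take $s=2Z^{C_1/2}\sqrt\theta$. If $s\le d$, then $v$ reaches the value $\theta$ on this segment, so $P(\theta h)\ge\theta h/(bs)$ and $\lambda(\theta h)\ge Z^{-C}h/b^2$. If $s>d$, then $\theta\ge Z^{-C}$, and the same bound follows from $\lambda(\theta h)\ge\theta h/b^2$. We conclude with \eqref{shape}.
\end{proof}

\begin{corollary}\label{up}
For each $\ep>0$ there is $C_\ep$ such that, if $h\le h_0$ and $r(h)\le r(h_0)$,
$$\lambda(h)\le C_\ep\Big(\frac{r(h_0)}{r(h)}\Big)^{\ep}\max\Big\{\lambda(h_0),\ \max_{i(h_0)\le i\le i(h)}Z_i(x)^{2A}\rho_i(x)^{1/2}\Big\}.$$
\end{corollary}

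\begin{proof}
Fix $\theta<1$ with $C_0\le\theta^{-\ep/2}$, and consider the heights $h'=\theta^lh_0\ge h$. If $N(h')\ge\max(Z^A,\theta^{-1/c_0})$, then $\lambda\le C_0\lambda(h')$ on $[\theta h',h']$ by \eqref{step}. Otherwise $\lambda\le C_\theta Z^{2A}\rho^{1/2}$ on that interval, by \eqref{shape} and \eqref{triv}. This proves the bound with the factor $(h_0/h)^{\ep/2}$. We may assume $\lambda(h)\ge\lambda(h_0)$. Since $h=\lambda(h)r(h)^2$, we then have $h_0/h\le(r(h_0)/r(h))^2$.
\end{proof}

Every $r\le r(h_0)$ equals $r(h)$ for some $h\le h_0$, and then $2^{-i(h)}\ge r$. By \eqref{triv}, the corollary therefore also bounds $L(x,r)$, using the levels $i\le\log_2(1/r)$.

\subsection{Proof of Theorem \ref{sec}}

Let $x$ be $\alpha$-regular. As $u$ is locally Lipschitz, $a(h)\ge r(h)\ge ch$. So $Z=h^{o(1)}$ and $\rho=a^\sigma h^{o(1)}$, and Corollary \ref{up} gives
$$\lambda(h)\le h^{o(1)}\max(1,a^{\sigma/2}).$$
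If $\sigma\le0$, then \eqref{shape} yields $N=h^{o(1)}$ and $a^{2+\sigma/2}=h^{1+o(1)}$, as claimed. If $\sigma>0$, it yields $b\ge h^{1/2+o(1)}$ and $a\le h^{1/(2+\sigma)+o(1)}$, with equalities as soon as $\lambda(h)\ge h^{o(1)}$.

We record a consequence for later use. If $u_x(y)=h$, then $|y-x|\le a(h)$ and $|\Gamma(y)-\Gamma(x)|\ge h/|y-x|$. So, at every $\alpha$-regular point,
\begin{equation}\label{exp}
|\Gamma(y)-\Gamma(x)|\ge|y-x|^{1+\max(\sigma,\sigma/2)+o(1)}\qquad(y\to x).
\end{equation}

From now on let $\sigma>0$. It remains to prove that $\lambda(h)\ge h^{o(1)}$ at $M_\alpha$-a.e.\ point. We first show that this holds once the eccentricity has been large enough at a single height. We then show that such a height exists almost everywhere.

\begin{lemma}\label{esc}
There are $A'\ge1$ and $\delta>0$, depending only on $\sigma$, with the following property. Put
$$H_n(x)=\sup_{j\ge0}\Big(2^{-\delta j}Z_{n+j}(x)+2^{\sigma j/2}\frac{\rho_{n+j}(x)}{\rho_n(x)}\Big).$$
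If $x$ is $\alpha$-regular and $N(h_0)\ge H_{i(h_0)}(x)^{A'}$ for some $h_0\le h_*$, then $\lambda(h)\ge h^{o(1)}$ as $h\to0$.
\end{lemma}

\begin{proof}
Put $n=i(h_0)$, $H=H_n(x)$, $\eta=\sigma/64$ and $D=A/(c_0\eta)$. Define $h_{l+1}=N(h_l)^{-c_0}h_l$ and $s_l=\log_2(h_0/h_l)$. We prove by induction that $\lambda(h_l)\ge2^{-\eta s_l}\lambda(h_0)$.

Assume this for $l$. Write $s=s_l$, $j=i(h_l)-n$, $N=N(h_l)$ and $\bar Z=H2^{\delta j}$, so that $\bar Z\ge\max(Z_n,Z_{n+j})$. We use \eqref{shape} at the heights $h_0$ and $h_l$. The relation $\lambda\approx N\rho^{1/2}$ gives
$$N\ge\bar Z^{-C}H^{A'}2^{\sigma j/4-\eta s}.$$
The relation $b^2\approx h/\lambda$ gives $b(h_l)\le\bar Z^C2^{-s/4}b(h_0)$, and hence
$$N\ge\bar Z^{-C}2^{s/4-j}.$$
Multiply the first inequality by the power $\sigma/8$ of the second. For an absolute constant $C_2$,
$$N^{1+\sigma/8}\ge\bar Z^{-C_2}H^{A'}2^{\sigma j/8+\eta s}.$$
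With $A'=2D+C_2$ and $\delta=\sigma/(8A')$, we obtain $N\ge\bar Z^D2^{\eta s/2}$. So \eqref{step} applies, and its loss satisfies $Z^{-A}\ge N^{-A/D}=(h_{l+1}/h_l)^\eta$. This completes the induction.

We have also shown that $s_1>0$ and $s_{l+1}\ge(1+c_0\eta/2)s_l$. By convexity $i(h_l)\le n+s_l+1$, so the actual loss in \eqref{step} on $[h_{l+1},h_l]$ is $2^{-o(s_l)}$. As $s_l$ grows geometrically, the product of the losses down to height $h$ is $h^{o(1)}$.
\end{proof}

Call $x\in\Omega_0$ \emph{trapped} if $N(h)<H_{i(h)}(x)^{A'}$ for all $h\le h_*$. The next proposition finishes the proof of Theorem \ref{sec}.

\begin{proposition}\label{trap}
Almost surely, for every solution, the set $\mathcal T$ of trapped points satisfies $M_\alpha(\mathcal T)=0$.
\end{proposition}

\begin{proof}
The idea is that $\rho_n^{1/2}$ decays on average, whereas the mass of $\Delta u$ is conserved from one scale to the next. We use this to show that $\mathcal T$ has no density point.

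Fix a large $\Lambda$, then a large integer $k$, and put $n'=n+k$. The constants $c,C$ may depend on $\Lambda,C_*,\alpha,\gamma$, but not on $u,n,k$. Consider the event
\begin{equation}\label{G1}
H_n(x)\le\Lambda,\qquad|X_n-X_n(x)|\le\Lambda\ \text{ on }B(x,2^{-n}).
\end{equation}

\emph{Step 1: a bound on the whole neighborhood.} Let $x$ be a trapped interior point of $\Omega_0$ satisfying \eqref{G1}, with $n$ large. Write $\rho=\rho_n(x)$. At a height of level $n$ we have $N\le C$. By \eqref{shape}, there is a radius $s=c2^{-n}$, with $c\le1$, such that $|\nabla u_x|\le C\rho^{1/2}s$ on $B(x,s)$.

Apply Lemma \ref{reg} to $u_x(x+s\,\cdot)/(\rho^{1/2}s^2)$. For $y\in B(x,s/2)$, the section at $y$ with height $h_0=c\rho^{1/2}s^2$ lies in $B(y,s/4)$. Its level is therefore at least $n$, and at $y$ we have $\lambda(h_0)\le C\rho^{1/2}$ and $c2^{-n}\le r(h_0)\le2^{-n}$. For $k$ large, Corollary \ref{up} gives
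\begin{equation}\label{all}
L(y,2^{-n'})\le C_\ep2^{\ep k}\rho^{1/2}V(y),\qquad V(y)=\sum_{i=n}^{n'}Z_i(y)^{2A}\Big(\frac{\rho_i(y)}{\rho_n(y)}\Big)^{1/2}.
\end{equation}

\emph{Step 2: a better bound at trapped points.} Put $\delta'=\gamma^2/(32(A+A'))$. Call $y$ \emph{calm} if
$$H_i(y)\le2^{\delta'k}\quad(n\le i\le n'),\qquad\rho_i(y)\le2^{-\gamma^2k/8}\rho_n(y)\quad(n+k/2\le i\le n').$$
Let $y\in B(x,s/2)$ be calm and trapped. Choose $h\le h_0$ with $r(h)=2^{-n'}$ at $y$. Its level $i$ lies in $[n,n']$, and $Z^AN\le2^{\gamma^2k/32}$. By \eqref{shape}, $a(h)\le Z^AN2^{-n'}$, which forces $i\ge n+k/2$. Using \eqref{shape} again,
\begin{equation}\label{calm}
L(y,2^{-n'})\le Z^AN\rho_i(y)^{1/2}\le C2^{-\gamma^2k/32}\rho^{1/2}.
\end{equation}

\emph{Step 3: most squares contain many calm points.} This step does not involve $u$. Let $B'=B(x+se_1/3,s/12)$. Let $\mathcal Q$ be the family of dyadic squares of side $2^{-n'-1}$ that meet $B'$. For $k$ large they lie in $B(x,s/2)$, at distance at least $s/5$ from $x$. Let $M'=M_\alpha/\rho^\alpha_{n'}$ be the chaos of the layers $j>n'$. We work under $\P^{\alpha,x}$. For $k$ large, the shift does not affect these layers on the squares of $\mathcal Q$.

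For $y\in Q\in\mathcal Q$, take $\pi_j=\alpha\delta_x+\alpha\mathbf 1_{j>n'}\delta_y$. Under $\P^\pi$, the sequence $(\log_2\rho_j(y))_{j\ge n}$ has independent Gaussian increments. Apart from a bounded number of steps, their mean is $-\gamma^2/2$ up to $n'$ and $-\sigma$ afterwards. Proposition \ref{tube} and the exponential maximal inequality give
$$\P^\pi(H_i(y)>t)\le Ct^{-\sigma/\gamma^2}\qquad(n\le i\le n',\ t\ge1).$$
With a Gaussian tail bound for the second condition, we get $\P^\pi(y\text{ is not calm})\le C2^{-c_1k}$ for some $c_1>0$. By the analogue of \eqref{root} for $M'$,
$$\E^{\alpha,x}\big[M'(\{y\in Q\text{ not calm}\})\big]\le C2^{-c_1k}|Q| .$$

Call $Q$ \emph{good} if its calm points have $M'$-mass at least $2^{-c_1k/2}|Q|$, and \emph{bad} otherwise. The law of $M'(Q)/|Q|$ is fixed and has negative moments. Markov's inequality thus shows that $Q$ is bad with probability at most $C2^{-c_1k/2}$.

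Let $y_Q$ be the center of $Q$. Weighting by $\rho_i(y_Q)/\rho_n(y_Q)$, whose mean is bounded, and using Proposition \ref{tube} with $p=4A$, we get $\E^{\alpha,x}[V(y_Q)^2]\le Ck^2$. By the Cauchy--Schwarz and Markov inequalities, the event
\begin{equation}\label{G2}
\sum_{Q\text{ bad}}|Q|\,V(y_Q)\le2^{-c_1k/8}4^{-n}
\end{equation}
has probability tending to $1$ as $k\to\infty$, uniformly in $n$. The same holds, for suitable constants $C_k$, for the event
\begin{equation}\label{G3}
M_\alpha(B(x,2^{-n}))\le C_k4^{-n}\inf_{B(x,2^{-n})}\rho^\alpha_{n'} .
\end{equation}
Also, \eqref{G1} has probability tending to $1$ as $\Lambda\to\infty$, uniformly in $n$. By Fatou's lemma and \eqref{root}, the following holds almost surely for $M_\alpha$-a.e.\ $x$. There are $\Lambda$ and $k$, with $k$ above any prescribed function of $\Lambda$, such that \eqref{G1}, \eqref{G2} and \eqref{G3} hold together for infinitely many $n$.

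\emph{Step 4: conclusion.} Let such an $x$ be trapped, and let $n$ be one of these integers, taken large. By \eqref{lap} and \eqref{T1},
$$\Delta u(B')\ge c\rho^{1/2}4^{-n},\qquad\Delta u(Q)\le C|Q|\,L(y,2^{-n'})\quad\text{for any }y\in Q.$$
Suppose that every good square contains a calm trapped point. Use \eqref{calm} on the good squares, and \eqref{all} with $\ep=c_1/16$ on the bad ones. We obtain
$$c\le C\big(2^{-\gamma^2k/32}+2^{-c_1k/16}\big),$$
which is false for $k$ large. So some good square has no calm trapped point. By \eqref{G3}, the complement of $\mathcal T$ then carries a proportion at least $c_k>0$ of $M_\alpha(B(x,2^{-n}))$. This happens for infinitely many $n$, so $x$ is not a density point of $\mathcal T$. The differentiation theorem for $M_\alpha$ gives $M_\alpha(\mathcal T)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\paragraph{Part 1.} Let $\mathcal H^q_\infty$ denote Hausdorff content. Put $r=2^{-n}$, $L=L(x,r)$, $B=B(x,r)$ and $t=(q-1)_+$, where $0<q\le2$. We claim that
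\begin{equation}\label{cont}
\mathcal H^q_\infty\big(\Gamma(B(x,r/2))\big)\le C(rL)^{q-2t}\mu(B)^t .
\end{equation}
For $q\le1$ this is the bound by the diameter. Let $q>1$ and $\tau>0$. The function $u^\tau=u+\tau|y|^2/2$ is uniformly convex. So $\nabla u^\tau(B)$ contains the disc of radius $\tau r/2$ around $\nabla u^\tau(y)$ for each $y\in B(x,r/2)$. By monotonicity, $|\nabla u^\tau(y)-\nabla u^\tau(y')|\ge|\Gamma(y)-\Gamma(y')|$. A $\tau r$-separated subset of $\Gamma(B(x,r/2))$ thus has cardinality at most
$$C(\tau r)^{-2}\MA(u^\tau)(B)\le C(\tau r)^{-2}\big(\mu(B)+\tau r^2L+\tau^2r^2\big),$$
where we used \eqref{add} and \eqref{lap}. Take $\tau=\mu(B)/(r^2L)$, which is at most $\pi L$. This gives \eqref{cont}.

By Corollary \ref{up}, $L\le C_{u,\ep}\,r^{-\ep}\sum_{i\le n}Z_i^{2A}\rho_i^{1/2}$ for $x\in\Omega_0$ and $n$ large. Also $\mu(B)\le2Z_n\rho_nr^2$. Since $q-2t\le1$, the content in \eqref{cont} is at most $C_{u,\ep}\,\Xi_n(x)$, where
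$$\Xi_n(x)=r^{q-\ep}\sum_{i\le n}Z_i^{2A}Z_n\,\rho_i^{q/2-t}\rho_n^t$$
does not depend on $u$. Weighting by $\rho_i^{q/2-t}\rho_n^t$ produces a law $\P^\pi$. With $\psi(p)=\gamma^2p(p-1)/2$, Proposition \ref{tube} therefore gives
\begin{equation}\label{Xi}
\E[\Xi_n(x)]\le Cr^{q-\ep}\sum_{i\le n}2^{i\psi(q/2)+(n-i)\psi(t)}\le Cr^{F(q)-2\ep},
\end{equation}
because $F(q)=q-\max\{\psi(q/2),\psi(t)\}$.

If $\dim K<F(q)-2\ep$, choose deterministic covers of $K\cap\Omega_0$ by discs $B(x_l,2^{-n_l-1})$, $x_l\in\Omega_0$, for which $\sum_l2^{-n_l(F(q)-2\ep)}$ tends to $0$. Along a subsequence, $\sum_l\Xi_{n_l}(x_l)\to0$ almost surely. Hence $\dim\Gamma(K\cap\Omega_0)\le q$ for every solution. This proves Part 1.

\paragraph{Part 2.} Take $q\in(1,2)$ with $\kappa=\xi(q/2)<\dim K$. Let $\nu$ be a Frostman measure of exponent $\kappa$ on a compact subset of $K$, and put $\alpha=\gamma q/2$. Then $\sigma<0$, and $\nu^\alpha$-a.e.\ point is $\alpha$-regular. By \eqref{exp}, the lower local dimension of $\Gamma_\#\nu^\alpha$ is almost everywhere at least
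$$\frac{\kappa-\alpha^2/2}{1+\sigma/2}=q .$$
So $\dim\Gamma(K)\ge q$. Let $\kappa$ increase to $\dim K$ and use Part 1.

\paragraph{Part 3.} The upper bound follows from Part 1 and Fubini's theorem. The lower bound rests on an energy estimate.

\begin{proposition}\label{energy}
Let $0<s<2$. Put $\alpha=\gamma(s-1)_+$ if $s<4/3$, and $\alpha=\gamma s/2$ otherwise. Almost surely, for every solution, $M_\alpha|_\Omega$ is carried by countably many compact sets $E$ such that
$$\iint_{E\times E}\frac{M_\alpha(dx)\,M_\alpha(dy)}{|\Gamma(x)-\Gamma(y)|^s\,|x-y|^t}<\infty\qquad\text{for all }t<2-F(s).$$
\end{proposition}

\begin{proof}
By Egorov's theorem, we may choose the sets $E$ so that $\alpha$-regularity, \eqref{exp} and Theorem \ref{sec} hold uniformly on each of them. In this proof, a factor $r^{o(1)}$ lies between $c_\ep r^\ep$ and $C_\ep r^{-\ep}$ for every $\ep>0$. Put $D=2-\alpha^2/2$. For $x\in E$ and convex $U\subset B(x,r)$, \eqref{T1} gives
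\begin{equation}\label{Ma}
M_\alpha(B(x,r))=r^{D+o(1)},\qquad M_\alpha(U)\le r^{D-1+o(1)}b_U .
\end{equation}
It is enough to prove, uniformly in $x\in E$, that
\begin{equation}\label{shell}
\int_{E\cap\{r/2\le|y-x|<r\}}|\Gamma(x)-\Gamma(y)|^{-s}M_\alpha(dy)\le r^{2-F(s)+o(1)} .
\end{equation}
If $s\ge4/3$, this follows from \eqref{exp} and \eqref{Ma}, since $D-s(1+\sigma/2)=2-F(s)$.

Let $s<4/3$, so that $\sigma>0$. For $\delta\le r$, put $\mathcal A=\{y\in E\cap B(x,r):|\Gamma(y)-\Gamma(x)|\le\delta\}$. We claim that
\begin{equation}\label{curved}
M_\alpha(\mathcal A)\le\delta^{1+o(1)}r^{D-1}.
\end{equation}
The set $\mathcal A$ lies in a curved tube that depends on $u$, so we proceed scale by scale. Let $\mathcal A_\ell$ be the $\ell$-neighborhood of $\mathcal A$, for $\delta\le\ell\le r$, and put $\ell'=\sqrt{\delta\ell}$.

If $y,y'\in\mathcal A$ and $|y-y'|\le\ell$, then $u_y(y')\le2\delta\ell$. So $y'$ lies in $S_{3\delta\ell}(y)$, whose width is at most $\ell'\delta^{o(1)}$ by Theorem \ref{sec}. Take a maximal $\ell$-separated set $\{y_j\}\subset\mathcal A$. The discs $B(y_j,\ell/2)$ are disjoint subsets of $\mathcal A_\ell$, each of mass $\ell^D\delta^{o(1)}$. The set $\mathcal A_{\ell'}$ is covered by one convex subset of each $B(y_j,2\ell)$, of width at most $\ell'\delta^{o(1)}$. By \eqref{Ma},
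$$M_\alpha(\mathcal A_{\ell'})/\ell'\le\delta^{o(1)}M_\alpha(\mathcal A_\ell)/\ell .$$
Start from $\ell=r\le1$ and iterate a fixed number $l$ of times. The final radius is at most $\delta^{1-2^{-l}}$. As $l$ is arbitrary, \eqref{curved} follows.

On the shell in \eqref{shell}, we have $|\Gamma(y)-\Gamma(x)|\ge r^{1+\sigma+o(1)}$ by \eqref{exp}. The points where this distance exceeds $r$ contribute at most $r^{D-s+o(1)}$. For the others, sum \eqref{curved} over dyadic values of $\delta$. The total is at most $r^{D-s-(s-1)_+\sigma+o(1)}$, which equals $r^{2-F(s)+o(1)}$.
\end{proof}

Now let $F(s)<\kappa<\dim K$, and let $\nu$ be a Frostman measure of exponent $\kappa$ on a compact subset of $K$. Put $\nu_g=g_\#\nu$. Let $\mathcal G$ be a compact set of similarities. For $z\ne z'$, the map $g\mapsto(gz,gz')$ has Jacobian $|z-z'|^2$, and $|gz-gz'|$ is comparable to $|z-z'|$ on $\mathcal G$. Therefore
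\begin{equation}\label{two}
\int_{\mathcal G}\nu_g\,dg\le C\,dx,\qquad\int_{\mathcal G}\nu_g\otimes\nu_g\,dg\le C|x-y|^{\kappa-2}\,dx\,dy .
\end{equation}
Take $\alpha$ as in Proposition \ref{energy}, and note that $\alpha^2<\kappa$. Almost surely, for almost every $g$, the measure $\nu_g^\alpha$ exists, is nonzero and has no atom. Multiply the two inequalities in \eqref{two} by $\rho_n^\alpha(x)$ and $\rho_n^\alpha(x)\rho^\alpha_n(y)$ respectively. Apply Fatou's lemma to continuous test functions, compactly supported off the diagonal in the second case. We obtain the inequalities of measures
$$\int_{\mathcal G}\nu_g^\alpha\,dg\le CM_\alpha,\qquad\int_{\mathcal G}\nu^\alpha_g\otimes\nu^\alpha_g\,dg\le C|x-y|^{\kappa-2}M_\alpha\otimes M_\alpha .$$

Fix a solution, and apply Proposition \ref{energy} with $t=2-\kappa$. For almost every $g\in\mathcal G$ with $\operatorname{supp}\nu_g\subset\Omega$, the measure $\nu_g^\alpha$ charges one of the sets $E$, and $\Gamma_\#(\nu_g^\alpha|_E)$ has finite $s$-energy. Hence $\dim\Gamma(gK)\ge s$. The support of $\nu$ can be taken inside arbitrarily small discs around a fixed point of $K$, so the localization of Subsection \ref{cons} loses nothing. Letting $F(s)$ increase to $\dim K$ ends the proof.\qed

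\subsection{Proof of Theorem \ref{inv}}

\paragraph{Upper bound.} We may assume $q<2$. Let $q<\kappa<2$ and $s=2-\kappa$. Cover $\Omega_0$ by $O(4^n)$ discs $B_l$ of radius $2^{-n-1}$ centered in $\Omega_0$. By \eqref{Xi} and the Borel--Cantelli lemma, almost surely, for every solution and all large $n$,
$$\sum_l\mathcal H^s_\infty(\Gamma(B_l))\le2^{n(2-F(s)+3\ep)} .$$
Fix $g_1$. The set of $g_2$ for which $gK$ meets a given disc of radius $\delta\le1$ has area at most $C\delta^s$. So the number of $B_l$ that meet $\Gamma^{-1}(gK)$, integrated over $g_2$, is at most $C2^{n(2-F(s)+3\ep)}$. The Borel--Cantelli lemma gives $\dim(\Omega_0\cap\Gamma^{-1}(gK))\le2-F(s)+3\ep$ for almost every $g$. Let $\ep\to0$ and $\kappa\to q$.

\paragraph{Lower bound.} We use the intersection measures of Kahane and Mattila \cite{Ma}. Let $0<\kappa<q$, $s=2-\kappa$ and $0<t<2-F(s)$. Let $\nu$ be a Frostman measure of exponent $\kappa$ on $K$. Take a set $E$ from Proposition \ref{energy} with $M_\alpha(E)>0$. For a mollifier $\eta_\ep$, put
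$$\mu_{g,\ep}(dx)=(\nu_g*\eta_\ep)(\Gamma(x))\,\mathbf 1_E(x)\,M_\alpha(dx).$$
Let $\mathcal G=\{1\le|g_1|\le2,\ |g_2|\le R\}$, with $R$ large. The integral over $\mathcal G$ of the total mass of $\mu_{g,\ep}$ is a positive constant. By \eqref{two},
$$\int_{\mathcal G}(\nu_g*\eta_\ep)(y)\,(\nu_g*\eta_\ep)(y')\,dg\le C|y-y'|^{-s}.$$
Proposition \ref{energy} thus bounds the integral over $\mathcal G$ of the $t$-energy of $\mu_{g,\ep}$, and hence of its squared mass, uniformly in $\ep$.

By the Paley--Zygmund and Markov inequalities, $\mu_{g,\ep}$ has mass at least $c$ and $t$-energy at most $C$ on a set of $g$ whose measure is bounded below. A set of $g$ of positive measure has this property for infinitely many $\ep=1/l$. For these $g$, a weak limit is a nonzero measure of finite $t$-energy carried by $\Gamma^{-1}(gK)$. So $\dim\Gamma^{-1}(gK)\ge t$, and we let $\kappa\to q$ and $t\to2-F(2-q)$.\qed

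\appendix
\section{Background about the Monge--Amp\`ere equation}\label{app}

The following planar facts can be found in \cite{Fi}. The Monge--Amp\`ere measure of a convex function is $\MA(v)(E)=|\partial v(E)|$. It is weakly continuous under locally uniform convergence. By smooth approximation,
\begin{equation}\label{add}
\MA(v+\tau|y|^2/2)=\MA(v)+\tau\Delta v+\tau^2dy .
\end{equation}
The comparison principle states that if $v\ge\bar v$ in a bounded open set $O$, with equality on $\partial O$, then $\MA(v)(O)\le\MA(\bar v)(O)$. If $S$ is bounded and convex and $v=0$ on $\partial S$, Alexandrov's estimates read
\begin{equation}\label{alex}
|v(y)|^2\le C\,a_S\operatorname{dist}(y,\partial S)\,\MA(v)(S),\qquad\sup_S|v|^2\le C|S|\,\MA(v)(S).
\end{equation}
On such a set $S$, the Dirichlet problem with constant boundary data and a finite measure has a unique convex solution. The solution is smooth in $S$ if the measure has a smooth positive density.

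For a $C^1$ convex function $u$ we also use
\begin{equation}\label{lap}
c\,r\,\MA(u)(B(x,r/4))^{1/2}\le\Delta u(B(x,r))\le2\pi r^2L(x,r).
\end{equation}
The upper bound is the divergence theorem. For the lower bound, the circle averages $\varphi(t)$ of $u_x$ are convex with $\varphi(0)=0$. So $\varphi(t)\le t\varphi'(t)\le\Delta u(B(x,r))/2\pi$ for $t<r$. As $u_x$ is nonnegative and subharmonic, $u_x\le C\Delta u(B(x,r))$ on $B(x,r/2)$. This bounds $\nabla u_x$ on $B(x,r/4)$.

Finally we recall Pogorelov's estimate, in the form used in \cite{DaS,Sa}.

\begin{lemma}\label{pog}
Let $z$ be smooth and convex on the closure of a bounded convex set, and zero on its boundary. If $\det D^2z=m(y_1)>0$ and $|z_2|\le G$, then $|z|\,z_{22}\le5G^2$.
\end{lemma}

\begin{proof}
Rescale $y_2$ so that $G=1$, and consider an interior maximum of $\Psi=\ln(-z)+\ln z_{22}+z_2^2/2$. A shear $y_2\mapsto y_2+\kappa y_1$ preserves the equation and $\Psi$, so we may assume that $D^2z$ is diagonal there. Differentiating the equation in $y_2$ gives
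$$\sum_i\frac{z_{2ii}}{z_{ii}}=0,\qquad\sum_i\frac{z_{22ii}}{z_{ii}}=\sum_{i,j}\frac{z_{2ij}^2}{z_{ii}z_{jj}} .$$
The condition $\Psi_1=0$ reads $z_1/z=-z_{122}/z_{22}$. Therefore
$$0\ge\sum_i\frac{\Psi_{ii}}{z_{ii}}\ge\frac2z+z_{22}-\frac{z_2^2}{z^2z_{22}} .$$
So $|z|z_{22}\le1+\sqrt2$ at this point, and $|z|z_{22}\le(1+\sqrt2)\sqrt e<5$ everywhere.
\end{proof}

\end{document}
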